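\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\p}{\partial}
\newcommand{\wt}{\widetilde}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cL}{\mathcal L}
\newcommand{\fh}{\mathfrak h}

\title[Equality of Lyapunov exponents without pinching]{Equality of Lyapunov exponents for geodesic flows without curvature pinching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed negatively curved manifold of dimension at least three has constant curvature if the unstable Lyapunov exponents of its geodesic flow coincide for one fully supported ergodic measure with local product structure. No pinching is assumed, so this answers a question of Butler. We deduce that, unless the curvature is constant, the closed geodesics with a single unstable exponent have density zero. The proof compares the holonomy group of a nearly conformal closed geodesic with the directions in which the Anosov splitting fails to be smooth.
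\end{abstract}
\maketitle

\section{Introduction}

The geodesic flow of a real hyperbolic manifold expands all directions in a horosphere at the same rate. How much of this isotropy must be observed before one can conclude that a negatively curved metric is hyperbolic? By the work of Kanai \cite{Kan} and of Besson, Courtois and Gallot \cite{BCG}, a uniform bound on the conformal distortion is enough. Butler \cite{Bu1} showed that equality of Lyapunov exponents is also enough, provided it holds on every closed geodesic, or for one suitable invariant measure when the curvature is $1/4$-pinched. We show that a positive proportion of the closed geodesics suffices, and that the pinching can be dropped.

Throughout, $M$ is a closed connected $C^\infty$ Riemannian manifold of negative curvature and dimension $n+1\geq 3$, with universal cover $\wt M$ and fundamental group $\Gamma$. The geodesic flow $g^t$ on $SM$ has generator $\dot g$ and contact form $\theta$. We put $E=\ker\theta=E^u\oplus E^s$ and use $\omega=d\theta$ to identify $E^s$ with the dual of $E^u$. The strong foliations are $W^u,W^s$ and the weak ones are $W^{cu},W^{cs}$. Fix $0<a\le b$ such that, for $t\ge0$, the norms of $Dg^t|E^s$ and $Dg^{-t}|E^u$ are $O(e^{-at})$ and those of $Dg^{\pm t}$ are $O(e^{bt})$. We write $\la_+$ and $\la_-$ for the largest and smallest Lyapunov exponents of $Dg^t|E^u$, either for an ergodic measure or along a closed geodesic.

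Butler \cite[Theorem 1.1]{Bu1} proved that $M$ has constant curvature if $\la_+(\gamma)=\la_-(\gamma)$ for every closed geodesic $\gamma$. Our first theorem strengthens this.

\begin{thm}\label{periodic}
If the curvature of $M$ is not constant, then there is $c>0$ such that, among the closed geodesics $\gamma$ of length at most $T$, the proportion with
\[
\la_+(\gamma)-\la_-(\gamma)\le c
\]
tends to $0$ as $T\to\infty$. In particular, if the closed geodesics with a single unstable exponent have positive upper density, then $M$ has constant curvature.
\end{thm}

This is a consequence of a statement about invariant measures. A $g^t$-invariant measure $\mu$ determines a $\Gamma$-invariant measure $\bar\mu$ on the set of pairs $(\eta,\xi)$ of distinct points of the sphere $\p\wt M$, viewed as backward and forward endpoints of geodesics. We say that $\mu$ has \emph{local product structure} if every pair has a product neighborhood on which $\bar\mu$ has the same null sets as a product measure. This is weaker than the definition in \cite{Bu1}, which asks for a continuous density. It holds for the equilibrium state of every H\"older potential \cite{BR}, for instance for the Bowen--Margulis and harmonic measures.

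\begin{thm}\label{main}
Let $\mu$ be an ergodic, fully supported $g^t$-invariant probability measure with local product structure. If $\la_+(\mu)=\la_-(\mu)$, then $M$ has constant curvature.
\end{thm}

Under relative $1/4$-pinching this is \cite[Theorem 1.2]{Bu1}. Theorem \ref{main} answers the question, posed directly after that theorem, of whether the pinching can be removed. Full support cannot be omitted, as one sees by perturbing a hyperbolic metric away from a closed geodesic. We obtain no rate in Theorem \ref{periodic}, and we do not treat the case in which only some of the exponents coincide.

The closest earlier result without pinching is also due to Butler. In \cite{Bu2} he showed that measurable invariant conformal structures are continuous, and deduced that $M$ has constant curvature if $Dg^t|E^u$ is measurably irreducible. His paper \cite{Bu3} goes in another direction, characterizing the other rank one spaces by their periodic spectra. A scalar precedent for Theorem \ref{periodic} is the positive proportion Liv\v sic theorem of Dilsavor and Marshall Reber \cite{DM}.

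The obstacle left by \cite{Bu2} is an invariant subbundle of $E^u$. Under pinching, such a subbundle integrates to a $\Gamma$-invariant foliation of $\p\wt M$, and no such foliation exists. Without pinching, the subbundle need not be continuous and the boundary action need not be differentiable. We work instead on the stable and unstable manifolds of one nearly conformal closed geodesic, where holonomies exist and generate a group $H$. The hypothesis of Theorem \ref{main} makes $H$ amenable. The nonsmooth parts of $E^s$ and $E^u$ span spaces $\cR^u$ and $\cR^s$ of symmetric maps, and the key observation is that all products $\cR^u\cR^s$ lie in the Lie algebra of $H$. If $H$ is not conformal, this yields either a smooth invariant splitting of $E$ or a formally smooth isotropic subbundle. Both conflict with the geometry at infinity.

Several ideas come from other sources. We use Ledrappier's invariance principle \cite{Led} on nonuniform blocks, following Viana \cite{V} and Butler \cite{Bu2}, together with Kalinin's periodic approximation \cite{Kal}. The study of $E^s$ along unstable leaves modulo polynomials is inspired by the templates of Tsujii and Zhang \cite{TZ} and of Eskin, Potrie and Zhang \cite{EPZ}. The plan of Section \ref{isotropic} is to realize formal translations by sampling and truncation, and to reach a contradiction from rectangles along a stable ray. It is adapted from the strategy of OpenAI's preprint \cite{OAI} on Katok's entropy conjecture. No result of that preprint is used.

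Section \ref{background} constructs $H$ and proves that it is amenable. Section \ref{rough} relates $H$ to the Anosov splitting. Sections \ref{split} and \ref{isotropic} exclude the two alternatives above, and Section \ref{proofs} completes the proofs.

\section{Background on Holonomies}\label{background}

\subsection{The holonomy group of a closed geodesic}
Let $\beta$ be a H\"older exponent of $E^u$ and put $\vartheta=a\beta/2$. Let $\e>0$ be a sufficiently small numerical constant. A closed geodesic of length $\ell$ is \emph{nearly conformal} if $\la_+-\la_-<\vartheta$ along it and, for some $\Lambda>1$, the eigenvalues of $Dg^\ell|E^u$ have moduli in $(\Lambda^{1-\e},\Lambda^{1+\e})$.

Fix such a geodesic, and let $\cP\subset SM$ consist of its unit tangent vectors in both directions. Put
\[
\cU=\bigcup_{p\in\cP}W^u(p),\qquad \cS=\bigcup_{p\in\cP}W^s(p),\qquad \cX=\cU\cap\cS .
\]
We regard $\cU$ and $\cS$ as immersed manifolds with their own topologies. Since weak leaves are dense, for each $\delta>0$ some compact part of $\cS$ meets every unit unstable plaque in a $\delta$-dense set, and symmetrically for $\cU$. In particular $\cX$ is dense in each strong leaf of $\cU$ and of $\cS$.

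By Sternberg's theorem \cite{St}, $g^\ell|W^u(p)$ has a unique $C^\infty$ linearization tangent to the identity. Thus $W^u(p)$ is a vector space, and by uniqueness the flow acts linearly between these spaces. We write $x+Y$ for the translate of $x\in\cU$ by $Y\in E^u_x$. We obtain a parallel transport of $E^u$ along $W^u(p)$, and by duality one of $E^s$. The same holds along $W^s(p)$. The word \emph{parallel}, when unqualified, refers to these transports.

For $y\in W^u(q)\cap W^s(p)$ with $p,q\in\cP$, let $h_y:E^u_q\to E^u_p$ be the transport from $q$ to $y$ followed by the transport from $y$ to $p$. These maps, the maps $Dg^t$ over $\cP$, and the nonzero scalars generate a groupoid. The \emph{holonomy group} $H\subset GL(E^u_p)$ is the Zariski closure of its group of loops at $p$. We write $H^0$ for the identity component of the Lie group $H$ and $\fh$ for its Lie algebra. The group $H$ acts on $E^s_p$ by duality. Any $H$-invariant object at $p$ extends to flow invariant parallel fields over $\cU$ and $\cS$ which agree on $\cX$.

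\begin{lem}\label{odd}
A bounded $Dg^t$-invariant tensor of order three on $E$, defined along an orbit in $\cX$, is zero. The same holds for tensors in invariant subquotients compatible with the splitting $E^u\oplus E^s$.
\end{lem}

\begin{proof}
Each component has $i$ factors in $E^u$ and $3-i$ in $E^s$. The orbit is asymptotic to $\cP$ at both ends. Hence a nonzero component grows at least like $\Lambda^{(1-3\e)|t|/\ell}$, as $t\to\infty$ if $i\ge2$ and as $t\to-\infty$ otherwise.
\end{proof}

\subsection{The invariance principle}

\begin{prop}\label{amenable}
Under the hypotheses of Theorem \ref{main} there is a nearly conformal closed geodesic, and its holonomy group is amenable.
\end{prop}

\begin{proof}
The exponents of $\mu$ are limits of periodic exponents \cite{Kal} (see \cite[Section 2.3]{Bu1} for flows), which gives the geodesic. We show that the loops at $p$ preserve a probability measure on the manifold of full flags of $E^u_p$. By Moore's theorems, the stabilizer of such a measure is amenable and so is its Zariski closure; see \cite{Moo} and \cite[Sections 3.2 and 4.1]{Zim}.

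\emph{Measure classes.} By full support, the factors of $\bar\mu$ on two overlapping product neighborhoods are equivalent on the overlap. So the germ at $\xi$ of the class of the second factor is locally constant in $\eta\ne\xi$, hence constant. The same holds for the first factor. Thus $\bar\mu$ is equivalent to $\nu^-\times\nu^+$ off the diagonal, where $\nu^\pm$ are fully supported and $\Gamma$-quasi-invariant.

\emph{Holonomies.} Write $A^t_x=Dg^t|E^u_x$. Call $x$ \emph{$C$-bunched} if $\|A^t_x\|\|(A^t_x)^{-1}\|\le Ce^{\vartheta t}$ for all $t\ge0$. For $y\in W^s_{loc}(x)$ put $h_k=(A^k_y)^{-1}J_kA^k_x$, where $J_k$ is a fixed H\"older identification of nearby fibers. Then
\[
h_{k+1}=h_k\bigl(1+(A^k_x)^{-1}\delta_kA^k_x\bigr),\qquad \|\delta_k\|=O(e^{-a\beta k}).
\]
So $h_k$ converges uniformly over $C$-bunched $x$ to an isomorphism, the stable holonomy, and $y$ is $C'$-bunched. Holonomies extend to whole leaves by equivariance. Along $W^s(p)$ the same estimate shows that they equal the parallel transport, since the latter is equivariant and H\"older.

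Let $\Omega_C\subset\p\wt M$ be the compact set of endpoints of $C$-bunched vectors at a fixed base point. The union $\Omega=\bigcup_C\Omega_C$ is $\Gamma$-invariant. For $\xi\in\Omega$, holonomies and the flow identify all fibers of $E^u$ over the weak stable leaf of $\xi$ with one vector space $T^+_\xi$. By the flip $v\mapsto-v$ and duality, the fibers over the weak unstable leaf of $\eta\in\Omega$ are likewise identified with a space $T^-_\eta$. The geodesic from $\eta$ to $\xi$ gives an isomorphism $h(\eta,\xi):T^-_\eta\to T^+_\xi$. It is $\Gamma$-equivariant, and continuous on $\Omega_C\times\Omega_C$ off the diagonal. Since $\la_+(\mu)=\la_-(\mu)$, the set $\Omega$ is conull for $\nu^\pm$.

\emph{Invariance.} Choose a flow invariant lift of $\mu$ to the flag bundle of $E^u$, with conditional measures $m_x$. We use the following theorem of Ledrappier \cite{Led}. Suppose that a log-integrable matrix cocycle over an ergodic automorphism has a single exponent and is measurable for a decreasing generating $\sigma$-algebra. Then the conditional measures of any invariant lift to projective space are measurable for that $\sigma$-algebra. This applies to flags by the Pl\"ucker embedding.

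Choose an ergodic time $f=g^{t_0}$ with $t_0>0$. Choose also a generating measurable partition $\zeta$ subordinate to $W^s$ with $f\zeta(x)\subset\zeta(fx)$; see \cite[Lemma 3.1.1]{LY}. On each atom, spread an orthonormal frame at one point by stable holonomy. In these frames the matrix of $Df|E^u$ is constant on atoms. Now induce on the union of the atoms that have diameter at most $C$ and consist of $C$-bunched points. There the frames and their inverses are bounded, so the induced cocycle is log-integrable by Kac's lemma and has a single exponent. Ledrappier's theorem and invariance under $f$ show that $m_x$ is invariant under stable holonomy on a conull set. The unstable case is symmetric. We obtain equivariant families of measures $m^\pm$ on the flags of $T^\pm$ such that
\begin{equation}\label{match}
h(\eta,\xi)_*m^-_\eta=m^+_\xi
\end{equation}
for $\nu^-\times\nu^+$-almost every pair of distinct points.

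\emph{Extension.} Let $\Omega^\pm_C$ be the support of $\nu^\pm|\Omega_C$. Fixing two typical values of $\eta$ in \eqref{match} shows that $m^+$ has a continuous version on each $\Omega_C^+$. The same holds for $m^-$. Equivariance and \eqref{match} persist on these sets by continuity.

It remains to check that the endpoints of a lift $\tilde p$ of $p\in\cP$ lie in these sets. Let $\gamma\in\Gamma$ translate $\tilde p$ by $\ell$. Take a compact set $K\subset W^u(\tilde p)$ of $C$-bunched points whose forward endpoints have positive measure. The sets $g^{-j\ell}\gamma^jK$ converge to $\tilde p$, and their forward endpoints also have positive measure. By linearization, their distortion up to time $j\ell$ is comparable to that at $p$. So they are $C'$-bunched with $C'$ independent of $j$. Hence the forward endpoint of $\tilde p$ lies in some $\Omega^+_{C''}$, and the backward endpoint is treated in the same way. Now \eqref{match} and equivariance say that the maps $h_y$ and $Dg^t$ preserve a family of flag measures over $\cP$.
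\end{proof}

\subsection{A sampling lemma}
The next lemma turns bounds at finitely many points into bounds on all derivatives. Let $D\subset\R^n$ be a closed ball. A family of maps is \emph{uniformly smooth} if it is bounded in every $C^d$.

\begin{lem}\label{sample}
Let $\phi_j:D\to D$ be uniformly smooth maps with $\|D\phi_j\|\le\rho<1$. Let $B_j$ be uniformly smooth matrix functions on $D$, and let $\kappa>0$. Suppose that smooth vector functions $e_j$ satisfy
\[
e_{j+1}=B_j\,(e_j\circ\phi_j)+O(\kappa^j)\quad\text{in every }C^d.
\]
Suppose also that, for each $\delta>0$, we have $|e_j|\le C_\delta\kappa^j$ on a $\delta$-dense subset of $D$, which may depend on $j$. Then $e_j=O(\kappa^j)$ in every $C^d$. The constants depend only on the given bounds and on the norms of $e_0$.
\end{lem}

\begin{proof}
Take $d$ so large that $\rho^d\sup\|B_j\|\le\kappa/4$. The chain rule gives
\[
\|D^de_{j+1}\|_{C^0}\le\tfrac\kappa4\|D^de_j\|_{C^0}+C\|e_j\|_{C^{d-1}}+C\kappa^j .
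\]
For any $\e'>0$, interpolation gives $\|e_j\|_{C^{d-1}}\le\e'\|D^de_j\|_{C^0}+C_{\e'}\|e_j\|_{C^0}$. Moreover $\|e_j\|_{C^0}\le C_\delta\kappa^j+\delta\|e_j\|_{C^1}$. Choosing $\e'$ and then $\delta$ small, we get
\[
C\|e_j\|_{C^{d-1}}\le\tfrac\kappa4\|D^de_j\|_{C^0}+C'\kappa^j.
\]
The claim follows by induction on $j$.
\end{proof}

\begin{cor}\label{conformal}
If $H$ preserves a conformal structure, then $M$ has constant curvature.
\end{cor}

\begin{proof}
Extend the structure over $\cU$ and $\cS$, and represent it by inner products of determinant one relative to the Sasaki metric. For large $T$, the maps $g^{-T}$ between unit unstable plaques along an orbit in $\cU$ are uniformly smooth contractions. Invariance of the structure is then a recursion as in Lemma \ref{sample}. On compact parts of $\cS$ the inner products are bounded, which provides the samples. So they are bounded on $\cU$. Hence $Dg^t|E^u$ has uniformly bounded conformal distortion on a dense set, and therefore everywhere. Now \cite[Theorem 1.1]{Bu1} applies.
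\end{proof}

\section{The Nonsmooth Part of the Anosov Splitting}\label{rough}

The Lagrangian complements of $E^u_x$ in $E_x$ form an affine space over $\operatorname{Sym}^2E^u_x$, the space of symmetric maps $E^s_x\to E^u_x$. Along an unstable leaf they form a smooth affine bundle, of which $E^s$ is a continuous section.

For $p\in\cP$, let $\cR^u_p\subset\operatorname{Sym}^2E^u_p$ be the smallest subspace such that $E^s$ is $C^\infty$ along $W^u(p)$ modulo the parallel extension of $\cR^u_p$. It exists because the parallel linear functionals that give smooth components form a vector space. Define $\cR^s_p\subset\operatorname{Sym}^2E^s_p$ in the same way, using $E^u$ along $W^s(p)$. Both are flow invariant.

\begin{prop}\label{product}
The spaces $\cR^u$ and $\cR^s$ are preserved by all the maps $h_y$, and hence by $H$. Moreover $\sigma\tau\in\fh$ for all $\sigma\in\cR^u_p$ and $\tau\in\cR^s_p$.
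\end{prop}

\subsection{Local estimates}
The local orbit space at $p$ is symplectic, and the weak leaves of $p$ are transverse Lagrangians in it. Choose symplectic coordinates $(u,s)\in E^u_p\oplus E^s_p$ with these leaves as axes. After composing with two cotangent lifts, we may assume that the coordinates linearize both axes. With $A=Dg^\ell_p$, the return map $f=(f_1,f_2)$ then satisfies $f(u,0)=(Au,0)$ and $f(0,s)=(0,As)$. Since $f$ is symplectic, we also have
\[
\p_sf_2(u,0)=A,\qquad \p_uf_1(0,s)=A .
\]
We use adapted Euclidean norms and a small ball $D$ in each axis.

Put $r=\Lambda^{-j}$. We write $O_*(r^k)$ for a quantity that is $O(r^{k-c\e})$ as $j\to\infty$, where $c$ is a numerical constant. For functions, the bound is meant in every $C^d$ with the same $c$. Only finitely many constants $c$ occur, and $\e$ is chosen small compared with their reciprocals.

In this section, $\xi$ and $\eta$ denote points of $\cX$ on the $u$-axis and the $s$-axis. Put $\xi_j=A^{-j}\xi$ and $\eta_j=A^j\eta$. The unstable plaque through $\eta_j$ is a graph $s=G_j(u)$. In the coordinate $u$, let $P_j(u)$ be the parallel transport of $E^u$ from $0$ to $u$ on this plaque, and let $\phi_j$ be the map $f^{-1}$ from plaque $j+1$ to plaque $j$. Symmetrically, the stable plaque through $\xi_j$ is a graph $u=F_j(s)$, with parallel transport $Q_j(s)$ of $E^s$.

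\begin{lem}\label{plaques}
The functions $G_j$, $\phi_j-A^{-1}$ and $P_j-1$ are $O_*(r)$, and $DG_j=O_*(r^2)$. The corresponding estimates hold for $F_j$ and $Q_j$.
\end{lem}

\begin{proof}
Plaques vary continuously, so $G_j\to0$ and $\phi_j\to A^{-1}$ in $C^\infty$. We have $G_{j+1}=f_2(\cdot,G_j)\circ\phi_j$, and $f_2(u,s)-As$ vanishes to second order in $s$. This gives $G_j=O_*(r)$ in $C^0$, and then in every $C^d$ by Lemma \ref{sample}. The estimate for $\phi_j$ follows. The recursion
\[
DG_{j+1}=A\,(DG_j\circ\phi_j)\,D\phi_j+O_*(r^2)
\]
gives the estimate for $DG_j$ in the same way.

Finally, $\phi_j$ respects parallel transport, $\phi_j(0)=0$ and $D\phi_j(0)=A^{-1}$. So $e_j=P_j^{-1}-1$ satisfies
\[
e_{j+1}=A(e_j\circ\phi_j)D\phi_j+O_*(r),\qquad e_j(0)=0.
\]
The linear part of this recursion multiplies Lipschitz constants by at most $\Lambda^{-1+3\e}+o(1)$. Hence $e_j=O_*(r)$ in $C^0$, and so in every $C^d$.
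\end{proof}

Write $E^s=\{(S(u)z,z)\}$ along the $u$-axis and $E^u=\{(Y,U(s)Y)\}$ along the $s$-axis. Invariance gives $S(Au)=A\cdot S(u)+B(u)$ with $B$ smooth, where the dot denotes the natural action on tensors. Let $\wt B$ be $B$ minus its cubic Taylor polynomial. The series
\[
S_0(u)=\sum_{j\ge0}A^j\cdot\wt B(A^{-j-1}u)
\]
converges in $C^\infty$ and is $O(|u|^4)$. The difference $S-S_0$ satisfies the invariance equation with a cubic polynomial in place of $B$.

Call a finitely supported signed measure $\alpha$ on the points $\xi$ a \emph{test measure} if it annihilates all polynomials of degree at most three. Putting $\sigma_\alpha=\int(S-S_0)\,d\alpha$, we get
\begin{equation}\label{test}
\int S(\xi_j)\,d\alpha(\xi)=A^{-j}\cdot\sigma_\alpha+O_*(r^4).
\end{equation}
The tensors $\sigma_\alpha$ form an $A$-invariant vector space. Modulo this space, $S-S_0$ agrees with a polynomial on a dense set, hence on $D$. By invariance, $E^s$ is smooth modulo this space on all of $W^u(p)$. So \emph{every element of $\cR^u_p$ is some $\sigma_\alpha$}. Symmetrically, every element of $\cR^s_p$ is some $\tau_{\alpha'}$, where $\int U(\eta_j)\,d\alpha'(\eta)=A^j\cdot\tau_{\alpha'}+O_*(r^4)$.

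\begin{proof}[Proof of Proposition \ref{product}]
We use twice the following fact: a linear recurrence sequence whose characteristic roots all have modulus greater than $\kappa$, and which is $O(\kappa^j)$, vanishes identically.

For large $j$, the plaques through $\xi_j$ and $\eta_j$ meet at a point $(u,s)\in\cX$. By Lemma \ref{plaques},
\begin{equation}\label{grid}
\begin{aligned}
u&=\xi_j+S(\xi_j)\eta_j+O_*(r^4),&\qquad DF_j(s)&=S(\xi_j)+O_*(r^3),\\
s&=\eta_j+U(\eta_j)\xi_j+O_*(r^4),& DG_j(u)&=U(\eta_j)+O_*(r^3),
\end{aligned}
\end{equation}
and $S(\xi_j)$ and $U(\eta_j)$ are $O_*(r^2)$.

\emph{Invariance.} Fix $\eta\in W^u(q)$. Let $S^{(j)}$ represent $E^s$ along the plaque through $\eta_j$, in the symplectic coordinates $(u,s-G_j(u))$. Let $\pi_j$ be the orthogonal projection with kernel $A^j\cdot h_\eta\cR^u_q$. The functions
\[
e_j=\pi_j\bigl(P_j^{-1}\cdot S^{(j)}\bigr)
\]
are smooth by the definition of $\cR^u_q$, and they are uniformly bounded. They satisfy $e_{j+1}=\pi_{j+1}A\cdot(e_j\circ\phi_j)$ up to a uniformly smooth term. So they are uniformly smooth by Lemma \ref{sample}.

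It follows that $\int e_j(\xi_j)\,d\alpha=O_*(r^4)$. On the other hand, at the points \eqref{grid} we have $S^{(j)}=DF_j(1-DG_j\,DF_j)^{-1}$. This gives $e_j(\xi_j)=\pi_jS(\xi_j)+O_*(r^3)$. By \eqref{test}, $\pi_j(A^{-j}\cdot\sigma_\alpha)=O_*(r^3)$. Applying $A^{-j}$, we find
\[
A^{-2j}\cdot\sigma_\alpha=O_*(r^5)\quad\text{modulo }h_\eta\cR^u_q .
\]
The roots of this sequence have modulus at least $\Lambda^{-4-4\e}$, so it vanishes. Thus $\cR^u_p\subset h_\eta\cR^u_q$. By flow invariance the same inclusion holds for every $h_y$. Any two orbits in $\cP$ are joined in both directions by orbits in $\cX$, so these inclusions are equalities. The proof for $\cR^s$ is symmetric.

\emph{Products.} At the point \eqref{grid}, the map $Y\mapsto(P_jY,DG_jP_jY)$ is the transport of $E^u_p$ through $\eta_j$. The map $z\mapsto(DF_jQ_jz,Q_jz)$ is the transport of $E^s_p$ through $\xi_j$. Their pairing under $\omega$ is a loop of the groupoid. That is,
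\[
Q_j(s)^T\bigl(1-DF_j(s)DG_j(u)\bigr)P_j(u)\in H .
\]
Take a chart of $GL(E^u_p)/H$ at the identity coset, with values in $\mathfrak{gl}(E^u_p)/\fh$ and with derivative the identity. Let $y_\eta(u)$ and $z_\xi(s)$ be the coordinates of $P_j(u)H$ and $(Q_j(s)^T)^{-1}H$. These functions depend on $j$, vanish at $0$, and are $O_*(r)$. We obtain
\begin{equation}\label{loop}
y_\eta(u)-z_\xi(s)=S(\xi_j)U(\eta_j)+O_*(r^5)\quad\text{modulo }\fh .
\end{equation}

To lowest order this says that $Dy_\eta(0)\xi_j=Dz_\xi(0)\eta_j+O_*(r^3)$. Letting $\xi$ run through a fixed basis, we see that $Dy_\eta(0)=\Delta_j(\eta_j)+O_*(r^2)$, where $\Delta_j$ is linear and independent of $\eta$. So \eqref{grid} gives
\[
y_\eta(u)=y_\eta(\xi_j)+\Delta_j(\eta_j)S(\xi_j)\eta_j+O_*(r^5).
\]
Up to $O_*(r^5)$, the first term on the right is a cubic polynomial in $\xi$ for each fixed $\eta$. The second is a quadratic polynomial in $\eta$ for each fixed $\xi$. A symmetric expansion holds for $z_\xi(s)$.

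Integrating \eqref{loop} against a product $\alpha\times\alpha'$ of test measures removes all of these terms and leaves
\[
(A^{-j}\cdot\sigma_\alpha)(A^j\cdot\tau_{\alpha'})=O_*(r^5)\quad\text{modulo }\fh .
\]
As before, this sequence vanishes. Taking $j=0$ gives $\sigma_\alpha\tau_{\alpha'}\in\fh$.
\end{proof}

Call a smooth section over $\cU$ \emph{regular} if, for all $p$ and $\eta$, its restrictions to the plaques through $\eta_j$ converge in $C^\infty$ to its restriction to the $u$-axis. Define regularity over $\cS$ symmetrically. Now that $\cR^u$ is known to be invariant, $\pi_j$ does not depend on $j$. The functions $e_j$ above are uniformly smooth and converge uniformly. So \emph{$E^s$ modulo $\cR^u$ is regular over $\cU$}, and likewise $E^u$ modulo $\cR^s$ is regular over $\cS$.

\subsection{Submodules}
Extending by zero, regard $\cR^u_p$ and $\cR^s_p$ as subspaces of $\mathfrak{sp}(E_p)$. We consider $E_p$ as a module over the Lie algebra generated by $\fh$, $\cR^u_p$ and $\cR^s_p$. This structure is preserved by the groupoid and by the flip.

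Since $H$ contains the scalars, every submodule splits as $L=L^u\oplus L^s$. Its $\omega$-orthogonal $L^\omega$ is again a submodule. Because $\cR^uL^s\subset L^u$, the parallel extension of $L$ along $W^u(p)$ depends only on $E^s$ modulo $\cR^u$. So it is a \emph{smooth} subbundle of $E$ along $W^u(p)$, and likewise along $W^s(p)$. If $L$ is $H$-invariant, then Lemma \ref{plaques} and the preceding paragraph show that it is regular over $\cU$ and over $\cS$.

Suppose now that $H$ is amenable. Then every irreducible real representation of $H^0$ is conformal. Indeed, the Lie algebra of the image is reductive with compact semisimple part, and its center acts by real or complex scalars.

\begin{lem}\label{simple}
Let $H$ be amenable and let $L$ be a simple submodule. Then each of $L^u$ and $L^s$ is zero or irreducible under $H^0$. If both are nonzero, then they have the same dimension, and every restriction $\sigma|L^s$ with $\sigma\in\cR^u$, and $\tau|L^u$ with $\tau\in\cR^s$, is zero or an isomorphism between them.
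\end{lem}

\begin{proof}
If $V\subset L^u$ is nonzero and $H^0$-invariant, then $V\oplus\cR^sV$ is a submodule by Proposition \ref{product}. So $V=L^u$ and $\cR^sL^u=L^s$. The symmetric statement holds for $L^s$.

Suppose that both parts are nonzero and that $\sigma|L^s\ne0$. Choose $\tau\in\cR^s$ with $B=\sigma\tau|L^u\neq0$. Since $\fh$ preserves $\cR^u$, we have $2\sigma\tau\sigma=(\sigma\tau)\cdot\sigma\in\cR^u$. Hence $(\sigma\tau)^2\in\fh$. So both $B$ and $B^2$ are infinitesimally conformal. Write $B=c+J$ with $c$ scalar and $J$ skew. Then $J^2$ is scalar, and so is $B^TB=c^2-J^2$. Thus $B$ is invertible and $\sigma$ maps $L^s$ onto $L^u$. By symmetry, each nonzero $\tau|L^u$ maps onto $L^s$. The lemma follows.
\end{proof}

\section{Invariant Splittings}\label{split}

\begin{prop}\label{semisimple}
If $H$ is amenable and the module $E_p$ is semisimple, then $H$ preserves a conformal structure.
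\end{prop}

\begin{proof}
Choose an isotypic component of $E_p$. If it lies in $E^u_p$ or in $E^s_p$, add to it the component of the dual type, which lies in the other one. By Lemma \ref{simple} we obtain a submodule $L$ with $\dim L^u=\dim L^s$ such that $L^u$ is isotypic under $H^0$. If $L=E_p$, then $H^0$ is conformal. In that case $H$ is compact modulo scalars and we are done.

Suppose that $L\neq E_p$, and let $L'$ be the sum of the remaining components. After exchanging $L$ and $L'$ if necessary, $k=\dim L^u=\dim L^s$ satisfies $n/2\le k<n$. We derive a contradiction.

\emph{The splitting is smooth.} The group $H$ permutes the isotypic components. So the conjugates of the projection onto $L$ along $L'$ form a finite commuting family, and distinct members are at distance at least $1$. Extend this family over $\cU$ and $\cS$. Its branches are smooth along both. They are bounded on compact parts of $\cS$, so Lemma \ref{sample} makes them uniformly smooth along $\cU$. Symmetrically they are uniformly smooth along $\cS$.

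Since $\cX$ is dense and closed under the local product, the family extends continuously to $SM$. Its local branches are uniformly smooth along $W^{cu}$ and $W^s$, and hence smooth by Journ\'e's lemma \cite{J}. On the simply connected manifold $S\wt M$ we choose a global branch. This is a smooth flow invariant splitting $E=L\oplus L'$ with uniform bounds, compatible with $E^u\oplus E^s$.

If $n=2$, then $L^u$ gives a line field on a fiber $S_x\wt M\cong S^2$, which is impossible. So $n\ge3$ and $k\ge2$.

The Frobenius tensors of $L\oplus\R\dot g$ and $L'\oplus\R\dot g$ vanish on $\cX$ by Lemma \ref{odd}, so both distributions are integrable. Their traces on an unstable leaf are two transverse foliations. These form a global product, because $g^{-t}$ moves any compact set into a product box. In particular, the leaves of $L^u$ are closed embedded submanifolds of the unstable leaves. They are noncompact for the same reason. Let $\cL^u(\eta,\xi)\subset\p\wt M\setminus\{\eta\}$ be the set of forward endpoints of the $L^u$-leaf through the geodesic $(\eta,\xi)$. Define $\cL^s(\eta,\xi)\subset\p\wt M\setminus\{\xi\}$ symmetrically.

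\emph{Spheres at infinity.} Let $\eta_0$ be the backward endpoint of a lift of an orbit in $\cP$. In its unstable leaf, the leaves of $L^u$ are parallel $k$-planes. Adding $\eta_0$ to one of them gives a topological $k$-sphere $\Sigma\subset\p\wt M$. We claim that
\begin{equation}\label{sphere}
\cL^u(\eta,\xi)=\Sigma\setminus\{\eta\}\quad\text{for all distinct }\eta,\xi\in\Sigma .
\end{equation}

Suppose that the equality holds for one pair $(\eta,\xi)$, and let $\eta'\in\cL^s(\eta,\xi)$. Join $\eta$ to $\eta'$ by an arc $J$ in this leaf. Since $k\ge2$, a closed subset of an arc does not separate $S^k$ and has no interior in it. So $\Sigma\setminus J$ is connected and dense in $\Sigma$.

Let $J'$ be a path in $\Sigma\setminus J$ starting at $\xi$. The rectangle $J\times J'$ misses the diagonal. Subdivide it and use the local product structure inside the leaves of $L\oplus\R\dot g$. This shows that $J'\subset\cL^u(\eta',\xi)$. Taking closures gives $\Sigma\setminus\{\eta'\}\subset\cL^u(\eta',\xi)$. Equality follows from invariance of domain, and $\eta'\in\Sigma$ because the leaf is not compact.

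Thus $\cL^s(\eta,\xi)$ is contained in $\Sigma\setminus\{\xi\}$. Being open and closed there, it is all of $\Sigma\setminus\{\xi\}$. So the equality in \eqref{sphere} persists when we move $\eta$ within $\Sigma$. It clearly persists when we move $\xi$, and it holds for $\eta=\eta_0$. This proves \eqref{sphere}.

Finally, choose another such endpoint $\eta_1\notin\Sigma$. The $L^u$-leaves in its unstable leaf are the fibers of a continuous map $\p\wt M\setminus\{\eta_1\}\to\R^{n-k}$. Since $n-k\le k$, the Borsuk--Ulam theorem gives two points of $\Sigma$ on one fiber. The closure $\Sigma'$ of that fiber also satisfies \eqref{sphere}. Hence $\Sigma'=\Sigma$, although $\eta_1\in\Sigma'\setminus\Sigma$.
\end{proof}

\section{Isotropic Subbundles}\label{isotropic}

In this section we show that $E_p$ is semisimple whenever $H$ is amenable. We will have to integrate a subbundle that is defined only over $\cU\cup\cS$. We first give it derivatives of all orders.

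\subsection{Transverse derivatives}
Consider a smooth fiber bundle over $SM$ with a smooth lift of the flow. A section is \emph{bismooth} if it consists of invariant smooth sections over $\cU$ and over $\cS$ that agree on $\cX$. At a point of $\cX$, the derivatives along $\cU$ and $\cS$ together define a full $1$-jet.

\begin{lem}\label{jets}
The $1$-jets of a regular bismooth section $\Theta$ extend to a regular bismooth section of the jet bundle. The resulting second partial derivatives of $\Theta$ commute.
\end{lem}

\begin{proof}
Use the coordinates of Section \ref{rough}, and fiber coordinates in which $\Theta$ vanishes on the $u$-axis. Invariance reads $\Theta\circ f=\Psi(u,s,\Theta)$, with $\Psi$ smooth and $\Psi(u,0,0)=0$.

Put $e_j(u)=\Theta(u,G_j(u))$. These functions are uniformly smooth by regularity. So $e_{j+1}=B_j(e_j\circ\phi_j)+O_*(r)$ with uniformly smooth $B_j$. For fixed $\xi\in\cX$ on the $u$-axis, $\Theta$ is smooth on the stable plaque through $\xi$. Hence $e_j=O_*(r)$ at the point where that plaque meets the graph of $G_j$. Lemma \ref{sample} gives $e_j=O_*(r)$ in every $C^d$. Since $G_j=\eta_j+O_*(r^2)$, we can now linearize:
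\begin{gather*}
e_{j+1}=\bigl(\p_s\Psi\,\eta_j+\p_\Theta\Psi\,e_j\bigr)\circ A^{-1}+O_*(r^2),\\
e_j(\xi)=\p_s\Theta(\xi,0)\,\eta_j+O_*(r^2).
\end{gather*}
Here the derivatives of $\Psi$ are taken at $(u,0,0)$.

Let $\eta$ run through a fixed basis, and define linear maps $M_j(u)$ by $M_j(u)\eta_j=e_j(u)$. Then
\[
M_{j+1}A=(\p_s\Psi+\p_\Theta\Psi\,M_j)\circ A^{-1}+O_*(r),\qquad M_j(\xi)\to\p_s\Theta(\xi,0).
\]
By Lemma \ref{sample} the $M_j$ are uniformly smooth. So they converge in $C^\infty$ to a smooth extension of $\p_s\Theta$ along the axis. By invariance and symmetry, the $1$-jet is bismooth.

Along the plaques through $\eta_j$, the derivative of $\Theta$ satisfies an affine recursion with uniformly smooth coefficients. It converges at the sample points, because it is smooth along their stable plaques. Lemma \ref{sample} therefore gives regularity.

At the sample points we also have $\p_ue_j=\p_u\Theta+\p_s\Theta\,DG_j=\p_s\p_u\Theta(\xi,0)\,\eta_j+O_*(r^2)$. So $\p_u\p_s\Theta=\lim\p_uM_j=\p_s\p_u\Theta$ at $(\xi,0)$. On $E^u\times E^u$ and $E^s\times E^s$ the second derivative is symmetric because $\Theta$ is smooth along leaves. Symmetry everywhere follows by invariance and density.
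\end{proof}

By iteration, $\Theta$ has a formal Taylor series at each point of $\cU$ and of $\cS$. Its coefficients are smooth along these manifolds, are compatible with differentiation along them, and agree on $\cX$.

\subsection{A flat connection}
Let $I=I^u\oplus I^s$ be an $H$-invariant isotropic submodule. It defines a regular bismooth subbundle of $E$. Its derivatives are bounded along each orbit in $\cX$, since such an orbit tends to $\cP$ within $\cS$ at one end and within $\cU$ at the other. By Lemma \ref{odd}, the Frobenius tensor of $I^\omega\oplus\R\dot g$ vanishes, and so do all its derivatives.

Thus, at each point, $I^\omega$ is formally integrable in the local orbit space. The Hamiltonian vector fields of its first integrals span $I$. They commute because $I$ is isotropic, and so do their lifts to $\ker\theta$. Declaring these fields parallel defines a formal flat torsion-free connection $\nabla$ on the leaves of $I$, as in Weinstein \cite{W}. It does not depend on the choice of first integrals, and it is determined by the $1$-jet of $I$. In particular, $\nabla$ gives an actual flat connection on $I$ along the $I^u$-planes in $\cU$ and along the $I^s$-planes in $\cS$.

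Fix $p\in\cP$ and let $\cW=W^s(p)$, viewed as a vector space. For $Y\in I^u_p$, write $Y(x)\in E^u_x$ for its parallel extension along $\cW$.

\begin{lem}\label{lift}
Parallel sections of $I^s$ over $\cW$ are $\nabla$-parallel along $I^s$-planes. Moreover,
\[
Y(x)=\wt Y(x)+\tau(x)Y ,
\]
where $\wt Y$ is a smooth section of $I$, linear in $Y$ and $\nabla$-parallel along $I^s$-planes, and $\tau:\cW\to\operatorname{Hom}(I^u_p,I^s_p)$ is continuous. If $x-x'\in I^s_p$, then $\tau(x)-\tau(x')\in\cR^s|I^u_p$. The same statements hold with $u$ and $s$ exchanged.
\end{lem}

\begin{proof}
For parallel sections $w,w'$ of $I^s$, the expression $\nabla_ww'$ is an invariant tensor of order three on $\cS$. Next, replace $E^u$ locally along a stable leaf by a smooth Lagrangian field that agrees with it modulo $\cR^s$. Let $\bar Y$ be the projection of $Y(x)$ to this field along $E^s$. Then $\bar Y$ is a smooth section of $I$. The map $Y\mapsto\nabla_w\bar Y$, taken modulo $\cR^s|I^u$, is a second well defined invariant tensor of order three.

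Both tensors are bounded along each orbit in $\cX$. In forward time this follows from continuity on $\cS$. In backward time it follows from Lemma \ref{plaques} and the regularity of $\nabla$ and of $E^u$ modulo $\cR^s$. So both vanish by Lemma \ref{odd}.

Now choose $\wt Y\equiv Y$ modulo $I^s$, smoothly on a linear complement of $I^s_p$ in $\cW$, and extend it by $\nabla$. The vanishing of the second tensor shows that $Y-\wt Y\in I^s$ everywhere, and that $\tau$ is constant modulo $\cR^s|I^u_p$ along $I^s$-planes.
\end{proof}

\subsection{Realization of translations}
We now lift $\cW$ to $S\wt M$. The translation $x+Y(x)$ is defined only for $x\in\cX$. We show that it extends to all $x\in\cW$.

\begin{prop}\label{realize}
There is a continuous map $e:\cW\times I^u_p\to S\wt M$ with $e(x,Y)\in W^u(x)$ and with the following properties.
\begin{enumerate}
\item The map $\zeta(x,Y)=(e(x,Y),\,Y,\,x+\tau(x)Y)$ is a homeomorphism onto a $C^2$ submanifold $Z$ of $S\wt M\times I^u_p\times\cW$.
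\item For $w\in I^s_p$, the manifold $Z$ carries a $C^1$ tangent vector field $(\hat w,0,w)$, which is linear in $w$.
\item If $x\in\cX$, then $e(x,Y)=x+Y(x)$, and $\hat w$ is the $\nabla$-transport of $w$ along the segment from $x$ to this point.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: the formal object.} Let $\Phi(x',Y)=\exp^\nabla_{x'}\wt Y(x')$. This is a formal power series in $Y$ whose coefficients are smooth in $x'\in\cW$. It defines a formal manifold $\{(\Phi(x',Y),Y,x')\}$ with tangent fields $(\p_w\Phi,0,w)$. For $x\in\cX$, the flatness of $\nabla$ and Lemma \ref{lift} give the following identities of Taylor series in $Y$:
\begin{equation}\label{formal}
\Phi(x+\tau(x)Y,Y)=x+Y(x),\qquad \p_w\Phi(x+\tau(x)Y,Y)=\hat w .
\end{equation}
Here $\hat w$ is as in (3).

\emph{Step 2: bounds on the coefficients.} Fix a ball $K\subset\cW$, a large $T$, and let $t=jT$. Use the Sasaki exponential map to identify a neighborhood of $g^{-t}\cW$ with a neighborhood of the zero section of its normal bundle. Carry tangent vectors to the zero section along normal geodesics. Since $\Phi(x',0)=x'$, we can solve formally for $x'$ in terms of $Y$ and the foot point $s$ of $g^{-t}\Phi$. This expresses the normal coordinate, the parameter $x'$, and the vector $Dg^{-t}\p_w\Phi$ as series
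\[
N=\sum_{k\ge1}N_k(s),\qquad \chi=\sum_{k\ge0}\chi_k(s),\qquad \Xi=\sum_{k\ge0}\Xi_k(s),
\]
where $k$ is the degree in $Y$. We claim that, uniformly on unit plaques centered in $g^{-t}K$ and in every $C^d$,
\begin{equation}\label{coeff}
N_k=O(e^{-kat}),\qquad \chi_k,\ \Xi_k=O(e^{(b-ka)t}).
\end{equation}

Argue by induction on $k$, treating $N_k$ first at each step. The passage from $t$ to $t+T$ is a uniformly smooth change of variables that preserves the zero section. So the new $N_k$ equals $B\,(N_k\circ\phi)$ plus a remainder. Here $\phi$ is the contraction $g^T$ between plaques and $B$ is uniformly smooth. The remainder is a polynomial with uniformly smooth coefficients in the derivatives of $N_1,\dots,N_{k-1}$, and in each of its monomials the indices add up to $k$. Likewise, the remainders for $\chi_k$ and $\Xi_k$ are linear in the derivatives of the lower coefficients of the same series. They are polynomial in the derivatives of $N_1,\dots,N_k$, again with indices adding up to $k$. By induction, the remainders have the sizes in \eqref{coeff}.

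For samples, take points $y=g^{-t}x$ of the plaque that lie over a fixed compact part of $\cU$. The vector $Y_t=Dg^{-t}Y(x)$ is unstable, so $|Y_t|\le Ce^{-at}|Y|$. Let $(s(Y),v(Y))$ be the foot point and normal coordinate of $y+Y_t$. Their terms of degree $k\geq1$ are $O(e^{-kat})$. By \eqref{formal},
\[
N(s(Y),Y)=v(Y),\quad \chi(s(Y),Y)=x+\tau(x)Y,\quad \Xi(s(Y),Y)=Dg^{-t}\hat w .
\]
The terms of degree $k$ in the last two right hand sides are $O(e^{(b-ka)t})$. Comparing terms of degree $k$ and using the inductive hypothesis bounds $N_k(y)$, $\chi_k(y)$ and $\Xi_k(y)$ as in \eqref{coeff}. Lemma \ref{sample} completes the induction.

\emph{Step 3: truncation.} Fix $R$, restrict to $|Y|<R$, and truncate the three series at degree $q$. For large $t$, the truncations of $N$ and $\chi$ define an actual smooth graph over $(s,Y)$. Applying $g^t$ to its first factor gives a submanifold $Z_t$ of $S\wt M\times I^u_p\times\cW$. The truncation of $\Xi$ gives a vector field $(\hat w_t,0,w)$ along $Z_t$.

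By \eqref{coeff}, the series $N$, $e^{-bt}\chi$ and $e^{-bt}\Xi$ have uniformly smooth coefficients as series in $e^{-at}Y$. We use three formal identities:
\begin{itemize}
\item the series at times $t$ and $t+T$ describe the same formal object;
\item the vector field is tangent to the formal manifold;
\item \eqref{formal} holds for each fixed $x\in\cX$, whose backward orbit stays over a compact part of $\cU$.
\end{itemize}
By Taylor's theorem, each of them holds for the truncations with an error $O(e^{(2b-qa)t})$ in $C^3$. Passing from time $-t$ to time $0$ multiplies the errors by at most $e^{Ct}$, where $C$ is independent of $q$. We choose $q$ so large that all errors at time $0$ are $O(e^{-t})$.

\emph{Step 4: the limit.} For fixed $Y$, the graph of the truncation of $N$ is $C^1$-close to the stable leaf. So it meets $W^{cu}_{loc}(g^{-t}x)$ in one point, with uniform transversality. This defines a continuous parametrization $\zeta_t(x,Y)$ of an open part of $Z_t$, for $x$ in the interior of $K$.

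By the first identity, the points $\zeta_t(x,Y)$ are uniformly Cauchy. So are the tangent planes and second fundamental forms of $Z_t$ at these points, and the vector fields with their first derivatives. By the third identity, the limit is given by (1) and (3) for $x\in\cX$. By density the limit $\zeta$ has the stated form for all $x$, satisfies $e(x,Y)\in W^u(x)$, and is independent of $K$ and $R$.

The map $\zeta$ is a topological embedding, because $x$ is determined continuously by the backward endpoint of $e(x,Y)$. The second fundamental forms are uniformly bounded, so discs of a fixed small radius in $Z_t$ centered at $\zeta_t(x,Y)$ converge in $C^2$ to a disc in $Z$. This disc is open in $Z$ by invariance of domain, which proves (1). The second identity gives (2).
\end{proof}

\subsection{Semisimplicity}

\begin{prop}\label{noisotropic}
If $H$ is amenable, then the module $E_p$ is semisimple.
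\end{prop}

\begin{proof}
Let $L_0$ be the sum of all simple submodules, and suppose that $L_0\neq E_p$. Then $L_0^\omega$ contains a simple submodule, so $I=L_0\cap L_0^\omega$ is nonzero. It is semisimple, isotropic, and invariant under the groupoid and the flip. The flip exchanges $E^u$ and $E^s$, so $I^u$ and $I^s$ are both nonzero.

Call $L\subset I$ a \emph{block} if $L^u$ and $L^s$ are nonzero and either $L$ is simple, or $L^u$ and $L^s$ are both simple submodules. Blocks exist because $I$ is semisimple, and the groupoid maps blocks to blocks.

We first claim that, for each block $L$, the map $\tau(x)|L^u$ is constant along $L^s$-planes. If $L^u$ is a submodule, then $\cR^sL^u=0$, and the claim follows from Lemma \ref{lift}. So let $L$ be simple.

Fix $(x_0,Y_0)$. For $Y$ near $Y_0$ and small $w\in I^s_p$, flow for unit time from $\zeta(x_0,Y)$ along $(\hat w,0,w)$. We arrive at a point $\zeta(x,Y)$ with
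\[
x+\tau(x)Y=x_0+\tau(x_0)Y+w .
\]
The map $(Y,w)\mapsto(Y,x)$ is continuous and injective, with values in $I^u_p\times(x_0+I^s_p)$. It is open by invariance of domain. Hence
\[
(Y,x)\mapsto(Y,x+\tau(x)Y)
\]
is injective near $(Y_0,x_0)$ in $I^u_p\times(x_0+I^s_p)$.

Suppose that $\tau|L^u$ does not have derivative zero at $x_0$ along $L^s$. Then there are $c>0$ and points $x_i\to x_0$ in $x_0+L^s$ such that $\tau_i=(\tau(x_i)-\tau(x_0))|L^u$ has norm at least $c|x_i-x_0|>0$. By Lemmas \ref{lift} and \ref{simple}, the $\tau_i$ lie in a vector space of maps $L^u\to L^s$ whose nonzero elements are invertible. So $Y_i=-\tau_i^{-1}(x_i-x_0)$ is bounded. But $x_i+\tau(x_i)Y_i=x_0+\tau(x_0)Y_i$, which contradicts local injectivity at a limit point of the $Y_i$. This proves the claim.

The claim says that parallel sections of $L^u$ are $\nabla$-parallel along $L^s$-planes in $\cS$. By symmetry, parallel sections of $L^s$ are $\nabla$-parallel along $L^u$-planes in $\cU$, for every block.

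Fix a block $L$ at $p$ and nonzero vectors $Y\in L^u$ and $w\in L^s$. By Proposition \ref{realize}(3), $\hat w\in E^s$ at $\zeta(x,Y)$ for $x\in\cX$, and hence for all $x$. Let $\zeta(x_t,Y)$ be the maximal integral curve of $(\hat w,0,w)$ with $x_0=p$, and put $y_t=e(x_t,Y)$. Then
\[
y_t\in W^u(x_t)\cap W^s(p+Y),\qquad x_t+\tau(x_t)Y=\tau(p)Y+tw .
\]
The points $x_t$ cannot stay bounded in $\cW$. Otherwise the curve would exist for all $t$, and the second equation would fail for large $t$.

So along some sequence, the backward endpoint of $x_t$ tends to the forward endpoint $\xi$ of $p$. The forward endpoint of $p+Y$ differs from $\xi$. Hence $y_t$ converges along this sequence to the vector $y\in W^s(p+Y)$ with backward endpoint $\xi$.

Let $\mathcal B$ be the open horoball at $\xi$ whose boundary carries $W^s(p)$. The horoball whose boundary carries $W^u(x_t)$ is externally tangent to $\mathcal B$ and contains the backward ray of $y_t$. So this ray avoids $\mathcal B$, and in the limit the backward ray of $y$ avoids $\mathcal B$. That is impossible, since this ray tends to $\xi$.
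\end{proof}

\section{Proof of Theorems \ref{periodic} and \ref{main}}\label{proofs}

\begin{proof}[Proof of Theorem \ref{main}]
Proposition \ref{amenable} gives a nearly conformal closed geodesic with amenable holonomy group $H$. By Propositions \ref{noisotropic} and \ref{semisimple}, $H$ preserves a conformal structure. Corollary \ref{conformal} shows that $M$ has constant curvature.
\end{proof}

\begin{proof}[Proof of Theorem \ref{periodic}]
Let $\mu$ be the Bowen--Margulis measure, $h$ its entropy, and $\la_1\ge\dots\ge\la_n$ its unstable exponents, with mean $\bar\la$. By Theorem \ref{main}, $\la_1=\dots=\la_k>\la_{k+1}$ for some $k<n$. Put $c=(\la_1-\bar\la)/2$. It suffices to prove the assertion for closed geodesics with length in $(T-1,T]$. Let $\mu_T$ be the normalized length measure on the corresponding orbits.

For a small $\delta_0>0$, let $B(x)$ be the set of $y$ with $d(g^tx,g^ty)\le\delta_0$ for $|t|\le T/2$. The Gibbs property gives $\mu(B(x))\ge C^{-1}e^{-hT}$. A closed orbit under consideration that meets $B(x)$ corresponds to a deck transformation moving $g^{-T/2}\tilde x$ to within a bounded distance of $g^{T/2}\tilde x$. There are boundedly many such transformations. The total length of the orbits is comparable to $e^{hT}$ by Margulis's theorem \cite{Mar}. So $\mu_T(B(x))\le Ce^{-hT}$. Fubini's theorem now gives, for every closed set $G$,
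\begin{equation}\label{transfer}
\mu_T\{y:B(y)\cap G=\emptyset\}\le C^2\mu(SM\setminus G).
\end{equation}

Fix a large integer $l$ and a small $\delta>0$, and put $t=T/l$. Let $G$ be the set of points at which, for $t'=t$ and $t'=2t$, the logarithms of the singular values of $Dg^{t'}|E^u$ are within $\delta t$ of the numbers $\la_it'$. By Oseledets' theorem, $\mu(G)\to1$ as $T\to\infty$.

If $x\in B(y)$, then after a bounded time shift the orbits of $x$ and $y$ are $O(e^{-aT/4})$-close for times in $[-T/4,T/4]$. For $l$ large this outweighs the growth of errors over time $2t$. So the singular values above at $x$ and at $y$ agree up to a bounded factor.

By \eqref{transfer} and the invariance of $\mu_T$, all but a vanishing proportion of our closed orbits $\gamma$ can therefore be cut into $l$ arcs of equal length with the following property. The maps $A_i$ induced on $\bigwedge^kE^u$ along these arcs, indexed cyclically, satisfy
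\[
\log\|A_i\|=k\la_1t+O(\delta t),\qquad \log\|A_{i+1}A_i\|=2k\la_1t+O(\delta t),
\]
and the ratio of the first two singular values of $A_i$ is at least $e^{(\la_k-\la_{k+1})t/2}$.

We apply the avalanche principle \cite[Chapter 2]{DK}. It states that if these ratios are at least $\kappa^{-1}$, if $\|A_{i+1}A_i\|\ge\rho\|A_{i+1}\|\|A_i\|$ for all $i$, and if $\kappa/\rho^2$ is small, then
\[
\log\|A_N\cdots A_1\|=\sum_{i=1}^{N-1}\log\|A_{i+1}A_i\|-\sum_{i=2}^{N-1}\log\|A_i\|+O(N\kappa/\rho^2).
\]
Its hypotheses hold for small $\delta$ and large $T$. Letting $N\to\infty$ gives $\la_+(\gamma)\ge\la_1-O(\delta)$. Taking determinants gives $\la_-(\gamma)\le\bar\la+O(\delta)$. For small $\delta$ it follows that $\la_+(\gamma)-\la_-(\gamma)>c$.
\end{proof}

\end{document}
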